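\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inrad}{inrad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\Rm}{\mathcal{R}}
\newcommand{\tc}{t_{\mathrm{cut}}}

\begin{document}

\title[Injectivity radius almost equal to the radius]
{Every closed manifold has a metric with injectivity radius almost equal to its radius}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

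Our aim is to decide whether a closed Riemannian manifold whose \textbf{cut time} is almost constant must have a special topology. We show that it need not, for two natural readings of ``almost constant''. Every closed manifold carries such metrics, even with the curvature bounded above by that of the unit sphere.

\subsection*{I. Manifolds with constant cut time}

Let $M$ be a closed connected Riemannian manifold of dimension $n\geq2$. The cut time $\tc(v)$ of a unit vector $v$ is the largest $t$ such that the geodesic $\gamma_v$ minimizes on $[0,t]$. It determines the \emph{injectivity radius}, the \emph{radius} and the \emph{diameter}:
\[
\inj M=\min_{SM}\tc\ \leq\ \rad M=\min_{p\in M}\max_{S_pM}\tc\ \leq\ \diam M=\max_{SM}\tc .
\]
The cases of equality are very rigid:
\begin{itemize}
\item If $\inj M=\rad M$, then $\tc$ is constant on some sphere $S_pM$. This forces $\pi_1(M)$ to have at most two elements, and $M$ to have the cohomology ring of a compact rank one symmetric space (the Bott--Samelson theorem, see \cite[chapters 5 and 7]{Besse}).
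\item If $\inj M=\diam M$, then $M$ is called a \emph{Blaschke manifold}. The Blaschke conjecture says that $M$ is then symmetric. See \cite{McKay} for its history, and the recent preprint \cite{OpenAI} for a proof.
\item When $\sec\leq1$ and $\inj M=\diam M=\pi$, the conjecture was proved by Rovenskii and Toponogov. A short proof is in \cite{SSW}.
\end{itemize}

\subsection*{II. The stability problem}

It is natural to ask whether the topological restrictions survive when equality is replaced by almost equality. The question is tied to Berger's work on pinching below $1/4$ \cite{Berger}. Durumeric \cite{Durumeric} obtained restrictions, such as $|\pi_1(M)|\leq2$, when $\inj M/\diam M$ is close to $1$. How close it has to be depends on a lower bound for the curvature.

Since the cases of equality need no assumption on the curvature, one would like a stability theorem that needs none either. Normalize $\inj M=\pi$. There are three natural hypotheses:
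\begin{itemize}
\item[(a)] $\tc$ is close to $\pi$ on one sphere $S_pM$. This says that $\inj M/\rad M$ is close to $1$, and corresponds to the Bott--Samelson theorem, which only looks at one point.
\item[(b)] $\tc$ is close to $\pi$ in $L^q(SM)$, for some finite $q$.
\item[(c)] $\tc$ is uniformly close to $\pi$. This says that $\inj M/\diam M$ is close to $1$.
\end{itemize}
We settle the problem for (a) and (b), in every dimension. Even together, they impose \emph{no restriction at all} on the smooth manifold $M$. We do not settle (c). For that hypothesis we only show that a lower bound smaller than $1/2$ on $\inj M/\diam M$ has no topological consequences.

\subsection*{III. Summary of results}

\begin{itemize}
\item Every closed manifold has a metric with $\sec\leq1$, $\inj\geq\pi$ and $\rad\leq\pi+\varepsilon$, in which a set of almost full volume has diameter at most $\pi+\varepsilon$: theorem \ref{main}.
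\item On every closed manifold, the supremum of $\inj/\rad$ is exactly $1$: corollary \ref{ratios}.
\item On every closed manifold, the cut time can be made almost constant in $L^q$, for any finite $q$: corollary \ref{cut time}.
\item Every compact manifold with boundary has a metric with $\sec\leq1$, strictly convex boundary, no closed geodesic shorter than $2\pi$, and arbitrarily small inradius: theorem \ref{thin}.
\end{itemize}

\section{Preliminaries}

\subsection*{Notation}
Manifolds and metrics are $C^\infty$. For a compact Riemannian manifold $Z$, possibly with boundary:
\begin{itemize}
\item $\Rm$ is the curvature operator, seen as a quadratic form on $\Lambda^2TZ$. We write $\Rm\leq1$ if $\Rm(\omega)\leq|\omega|^2$ for all $\omega$. This implies $\sec\leq1$.
\item $\ell(Z)$ is the infimum of the lengths of the non-constant closed geodesics, and is $\infty$ if there are none.
\item $\inrad Z$ is the maximum of the distance to $\partial Z$.
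\item $\partial Z$ is \emph{strictly convex} if the shape operator $X\mapsto\nabla_X\nu$ of the outer normal $\nu$ is positive definite.
\item $g_{S^m}$ is the metric of the unit sphere.
\end{itemize}

\subsection{A little background}

We use \textbf{Klingenberg's lemma} \cite[chapter 5]{CE}: a closed manifold with $\sec\leq1$ satisfies
\begin{equation}\label{Klingenberg}
\inj M\geq\min\{\pi,\ell(M)/2\}.
\end{equation}

From Morse theory \cite{Milnor} we use that a compact connected $n$-manifold with non-empty boundary is obtained from one disc by attaching finitely many handles, with indices between $1$ and $n-1$.

We also need the following facts on a \textbf{warped product} $g_B+w^2g_F$, where $w$ is a positive function on $B$ (see \cite{BO}):
\begin{itemize}
\item $\Rm$ is block diagonal for the splitting $\Lambda^2TB\oplus(TB\otimes TF)\oplus\Lambda^2TF$. Its eigenvalues on the three blocks are those of
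\begin{equation}\label{warped}
\Rm_B,\qquad -\frac{\Hess w}{w},\qquad \frac{\Rm_F-|\nabla w|^2}{w^2}.
\end{equation}
\item The projection to $F$ of a geodesic is either a regular reparametrization of a geodesic of $F$, or a point. In the second case, the projection to $B$ is a geodesic.
\item If $H\subset B$ is a hypersurface with unit normal $\nu$, the principal curvatures of $H\times F$ are those of $H$, together with $\nu(\log w)$.
\end{itemize}

\subsection{Metrics on a collar}

Consider a metric $dt^2+g_t$ on the product of a manifold $\Sigma$ and an interval. The shape operator of the levels of $t$ is $S=\frac12g_t^{-1}g_t'$. At a point where a geodesic $\gamma$ is tangent to a level, we have $(t\circ\gamma)''=\langle S\gamma',\gamma'\rangle$. This gives:

\begin{lem}\label{no maximum}
Along a non-constant geodesic, $t$ has no local maximum at a point where $S>0$.
\end{lem}

For $v\in T\Sigma$ and $\eta\in\Lambda^2T\Sigma$, the Riccati, Codazzi and Gauss equations give
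\[
\Rm(\partial_t\wedge v+\eta)=-\langle(S'+S^2)v,v\rangle+2C(v,\eta)+\Rm_{g_t}(\eta)-\langle(\Lambda^2S)\eta,\eta\rangle ,
\]
where $C(v,X\wedge Y)$ equals $\langle(\nabla_XS)Y-(\nabla_YS)X,v\rangle$, up to a sign convention.

Now replace $g_t$ with $e^{2u(t)}g_t$, and let $\widetilde\Rm$ be the new curvature operator. The connection of each level is unchanged, and $S$ becomes $S+u'I$. The bivector $\tilde\omega=e^{-u}\partial_t\wedge v+e^{-2u}\eta$ has square norm $|v|^2+|\eta|^2$ in the new metric. Substituting in the formula above, we find
\begin{equation}\label{stretching}
\begin{split}
\widetilde\Rm(\tilde\omega)={}&\Rm(\partial_t\wedge v+e^{-u}\eta)-(u''+u'^2)|v|^2-2u'\langle Sv,v\rangle\\
&-\big\langle\big(\Lambda^2(S+u'I)-e^{-2u}\Lambda^2S\big)\eta,\eta\big\rangle .
\end{split}
\end{equation}
The norms and scalar products of $v$ and $\eta$ are always those of the old metric.

\section{Statement of results}

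\subsection{Results}

\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of dimension $n\geq2$, and let $\varepsilon>0$. There are a Riemannian metric on $M$, a point $p\in M$ and an open set $U\subset M$ such that:
\begin{enumerate}
\item $\Rm\leq1$ and $\inj M\geq\pi$.
\item $d(p,x)\leq\pi+\varepsilon$ for all $x\in M$.
\item $\vol U\geq(1-\varepsilon)\vol M$, and $d(x,y)\leq\pi+\varepsilon$ for all $x,y\in U$.
\end{enumerate}
\end{theorem}

By the Bott--Samelson theorem, (1) and (2) cannot hold with $\varepsilon=0$ unless $M$ has the cohomology ring of a compact rank one symmetric space.

\begin{cor}\label{ratios}
For $M$ as above, taking the supremum over all Riemannian metrics,
\[
\sup_g\frac{\inj(M,g)}{\rad(M,g)}=1,\qquad\qquad \sup_g\frac{\inj(M,g)}{\diam(M,g)}\geq\frac12 .
\]
\end{cor}

\begin{cor}\label{cut time}
Let $\mu$ be the Liouville probability measure on $SM$ for a metric given by theorem \ref{main}. Then $\pi\leq\tc\leq2\pi+2\varepsilon$, and $\mu\{\tc>\pi+\varepsilon\}\leq2\varepsilon$. In particular, for every finite $q$, $\|\tc-\pi\|_{L^q(\mu)}$ tends to $0$ with $\varepsilon$.
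\end{cor}

The main step in the proof is a result on manifolds with boundary.

\begin{theorem}\label{thin}
Let $W$ be a compact connected manifold of dimension $n\geq2$ with non-empty boundary, and let $\varepsilon>0$. Then $W$ has a metric with strictly convex boundary such that $\Rm\leq1$, $\ell(W)\geq2\pi$ and $\inrad W\leq\varepsilon$.
\end{theorem}

\subsection{Examples}\label{examples}

The model for our metrics is the suspension of a large sphere:
\[
d\sigma^2+A^2\sin^2\!\sigma\;g_{S^{n-1}},\qquad 0\leq\sigma\leq\pi,\quad A\gg1 .
\]
Away from the two poles its curvature is at most $1$. Its volume is huge, but its diameter is $\pi$: two points can be joined through either pole, and the lengths of the two paths add up to $2\pi$. We will smooth one pole and put the topology of $M$ in the place of the other.

When $M$ is the $2$-torus, the second pole is replaced by a tiny disc with two very narrow bands, each of length about $2\pi$. This surface is not small, but all its points are near its boundary. So they are all at distance about $\pi$ from the first pole.

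A large volume cannot be avoided in general. For given $n$ and $V$, the closed $n$-manifolds with $\inj\geq\pi$ and $\vol\leq V$ fall into finitely many homotopy types \cite{Yamaguchi}.

\subsection{Relation to previous results in the literature}

The idea of making almost all of $M$ into a geodesic ball is due to Weinstein \cite{Weinstein}, who changed the metric on a disc that comes close to every point. This controls the geodesics from the center of the disc. It says nothing about the injectivity radius at the other points, which is the difficulty in theorem \ref{main}.

Berestovskii \cite{Berestovskii} proved that every finite polyhedron carries a CAT(1) metric. His metrics are singular, and their diameter depends on the triangulation. The metrics of theorem \ref{main} are CAT(1), smooth, and have diameter at most $2\pi+2\varepsilon$.

Theorem \ref{thin} is in contrast with the result of Alexander and Bishop \cite{AB}: under two-sided bounds for the curvature and the second fundamental form, a manifold of small inradius is an interval bundle.

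Our tools are classical. Warping with convex functions goes back to Bishop and O'Neill \cite{BO}, and large cone angles are smoothed in a similar way by Gromov and Thurston \cite{GT}. Changing the cross section of a fast growing collar is a device of Farrell and Jones \cite{FJ}. Pigola and Veronelli \cite{PV} extend negatively curved metrics beyond a convex boundary. Wang and Zhu \cite{WZ} attach $1$-handles keeping a negative curvature operator and a convex boundary. Handles of higher index require some positive curvature in general, and the point of proposition \ref{handle} is that it can be introduced without creating thickness or short closed geodesics.

\section{Collars, caps and handles}

\subsection{Main idea}

Fix a number $0<\delta<1/2$ for the whole section.

\begin{dfn}
A compact Riemannian manifold $Z$ with non-empty boundary is \textbf{admissible} iff $\Rm\leq1$, $\partial Z$ is strictly convex and $\ell(Z)\geq2\pi-4\delta$.
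\end{dfn}

We first show that, within a thin collar, the boundary of an admissible manifold can be given a large multiple of any metric we like. Then we build a \emph{cap}: a disc that fits onto a spherical boundary of this kind, and that no geodesic can enter and leave in time less than $2\pi-4\delta$. A thin tube around a cap of dimension $j$ serves as a $j$-handle, and a cap of dimension $n$ closes the manifold.

\subsection{Changing the metric of the boundary}

\begin{lem}\label{collar}
Let $Z$ be admissible, of dimension $n$. There is a non-empty open set $P\subset\partial Z$ with the following property. For any metric $h$ on $\partial Z$ and all sufficiently large $k$, there is another admissible metric on $Z$, with the same inradius, such that:
\begin{enumerate}
\item Near $\partial Z=\{t=0\}$ it is $dt^2+b^2e^{2kt}h$, with $t\leq0$, for a constant $b\geq1$.
\item Any two points of $P$ are at distance at most $3\delta$ in $Z$.
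\item Its volume is at most $Vb^{n-1}$, where $V$ does not depend on $k$.
\end{enumerate}
\end{lem}

\begin{proof}
Write the metric as $dt^2+g_t$ on a collar $\partial Z\times[-T,0]$, with $T\leq\delta$ so small that $S>0$ there. Let $P$ be any non-empty open set of diameter at most $\delta$ for $g_{-T}$.

Given $h$, choose a smooth family of metrics $h_t$ with $h_t=g_t$ for $t\leq-T/2$ and $h_t=h$ for $t\geq-T/4$. Choose also a smooth convex function $u_1$ with $u_1=0$ for $t\leq-3T/4$ and $u_1'=1$ for $t\geq-T/2$. Set $u=ku_1$, and replace the metric on the collar with
\[
dt^2+e^{2u(t)}h_t .
\]
We apply \eqref{stretching}, taking $dt^2+h_t$ as the old metric. Note that $u,u',u''\geq0$.

For $t\leq-T/2$, the first term of \eqref{stretching} is at most $|v|^2+e^{-2u}|\eta|^2\leq|\tilde\omega|^2$. The eigenvalues $s_i$ of $S$ are positive, so
\[
(s_i+u')(s_j+u')-e^{-2u}s_is_j\geq0 ,
\]
and all the terms that are subtracted are non-negative. Thus $\widetilde\Rm\leq1$, and also $S+u'I>0$.

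For $t\geq-T/2$, we have $u'=k$ and $u''=0$, while $\Rm$ and $S$ are bounded independently of $k$. Hence
\[
\widetilde\Rm(\tilde\omega)\leq\big(C_0(1+k)-k^2\big)|\tilde\omega|^2
\]
for a constant $C_0$. For large $k$ we get $\widetilde\Rm<0$ and $S+kI>0$.

All the levels of the collar are therefore strictly convex. By lemma \ref{no maximum}, no closed geodesic meets $\{t>-T\}$, so the new metric is admissible. The function $t$ is still minus the distance to the boundary, and nothing has changed outside the collar. So the inradius is the same.

Property (1) holds with $b=e^{u(0)}$. For (2), go down to the level $-T$, move within that level, and come back. Property (3) follows from $e^u\leq b$.
\end{proof}

\subsection{The cap}

\begin{lem}\label{cap}
Let $j\geq1$, $k\geq2/\delta$ and $b\geq1$. There is a rotationally symmetric metric on the closed $j$-dimensional disc $D$ such that:
\begin{enumerate}
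\item $\Rm\leq1$.
\item Near $\partial D=\{t=0\}$ it is $dt^2+b^2e^{2kt}g_{S^{j-1}}$, with $t\geq0$.
\item The radii of $D$ have length at most $\pi+\delta$.
\item A non-constant geodesic of $D$ that is closed, or has both ends on $\partial D$, has length at least $2\pi-4\delta$.
\item $\vol D\geq c_j(kb)^{j-1}$, where $c_j>0$ depends only on $j$.
\end{enumerate}
\end{lem}

\begin{proof}
For $j=1$, take an interval of length $2\pi$. For $j\geq2$ the metric will be $d\sigma^2+f^2g_{S^{j-1}}$, with the boundary at $\sigma=\sigma_0$ and the center at $\sigma=\sigma_1$. By \eqref{warped}, property (1) holds if
\begin{equation}\label{conditions on f}
f''\geq-f,\qquad f^2+f'^2\geq1 .
\end{equation}

\emph{Near the boundary.} Let $\kappa(t)\geq-1$ be a smooth function equal to $k^2$ for $t\leq\delta/4$ and to $-1$ for $t\geq\delta/2$. Solve
\[
f''=\kappa f,\qquad f(0)=b,\quad f'(0)=kb .
\]
Then $f=be^{kt}$ for $t\leq\delta/4$, which gives (2). The polar angle $\phi$ of the vector $(f',f)$ satisfies
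\[
0<\phi(0)\leq1/k,\qquad \phi'=\cos^2\phi-\kappa\sin^2\phi\leq1 .
\]
It cannot reach $0$, where its derivative would be $1$. So $0<\phi\leq\delta$ on $[0,\delta/2]$, and $f$ and $f'$ are positive there. On that interval $(f^2+f'^2)'=2(1+\kappa)ff'\geq0$, so \eqref{conditions on f} holds.

Put $\sigma=t+\sigma_0$, where $\sigma_0=\phi(\delta/2)-\delta/2$ satisfies $|\sigma_0|\leq\delta/2$. For $t\geq\delta/2$, and in particular for $\sigma\geq\delta$, we have
\[
f=A\sin\sigma,\qquad A\geq kb>1 .
\]
This function satisfies \eqref{conditions on f}, and we keep it up to $\sigma=\pi-\delta$. Property (5) follows.

\emph{Near the center.} Let $\beta\geq0$ be a non-zero smooth function with support in $(0,\delta/2)$. For $\lambda\geq0$, define
\[
F(r)=\sin r+\lambda\int_0^r\sin(r-x)\beta(x)\,dx .
\]
We have $F''+F=\lambda\beta\geq0$, and $F'>0$ on $[0,\pi/2)$. So $F^2+F'^2$ is non-decreasing on that interval, and $F$ satisfies \eqref{conditions on f} there. For $r\geq\delta/2$,
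\[
F(r)=A_\lambda\sin(r-r_\lambda),\qquad\text{where}\quad A_\lambda e^{ir_\lambda}=1+\lambda\int e^{ix}\beta(x)\,dx
\]
and $0\leq r_\lambda\leq\delta/2$. The modulus $A_\lambda$ goes continuously from $1$ to $\infty$, so we can choose $\lambda$ with $A_\lambda=A$.

Set $\sigma_1=\pi+r_\lambda$, and $f(\sigma)=F(\sigma_1-\sigma)$ on $[\pi-\delta,\sigma_1]$. This agrees with $A\sin\sigma$ for $\sigma\leq\pi-\delta/2$. Near the center the metric is that of the unit sphere, so it is smooth. Property (3) holds because $\sigma_1-\sigma_0\leq\pi+\delta$.

\emph{Geodesics.} By construction, $f'>0$ for $\sigma<\pi/2$ and $f'<0$ for $\sigma>\pi/2$. Thus $f>A\sin\delta$ exactly when $\delta<\sigma<\pi-\delta$. Let $\gamma$ be a unit speed geodesic as in (4), with Clairaut constant $c\geq0$. Away from the center,
\[
\dot\sigma^2=1-\frac{c^2}{f^2},\qquad \ddot\sigma=\frac{c^2f'}{f^3} .
\]

Suppose first that $c\leq A\sin\delta$. Then $\sigma\circ\gamma$ has no critical point with $\delta<\sigma<\pi-\delta$. At a critical point with $\sigma\leq\delta$ we have $\ddot\sigma>0$, and at one with $\pi-\delta\leq\sigma<\sigma_1$ we have $\ddot\sigma<0$. Therefore the maximum of $\sigma$ along $\gamma$ is at least $\pi-\delta$, and the minimum is at most $\delta$. The geodesic crosses the region $\delta\leq\sigma\leq\pi-\delta$ at least twice, so its length is at least $2\pi-4\delta$.

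Suppose now that $c>A\sin\delta$. Then $\gamma$ stays in the region $\delta<\sigma<\pi-\delta$, so it is closed. There $f=A\sin\sigma$, and the two equations above show that $\xi=\cos\sigma$ satisfies $\ddot\xi=-\xi$. If $\xi$ is not identically zero, the length of $\gamma$ is a multiple of $2\pi$. Otherwise $\gamma$ is a closed geodesic of the equator, which is a round sphere of radius $A>1$. This proves (4).
\end{proof}

\subsection{Attaching a handle}

\begin{prop}\label{handle}
Let $Z$ be admissible, of dimension $n$. Let $Z'$ be the smooth manifold obtained by attaching to $Z$ a handle of index $j$, with $1\leq j\leq n-1$. For any $\alpha>0$, $Z'$ has an admissible metric with $\inrad Z'\leq\inrad Z+\alpha$.
\end{prop}

\begin{proof}
The attaching map identifies an open subset of $\partial Z$ with $S^{j-1}\times\mathbb{R}^{n-j}$. Let $y$ be the coordinate in the second factor. Choose a metric $h$ on $\partial Z$ that equals $g_{S^{j-1}}+|dy|^2$ for $|y|\leq1$, and apply lemma \ref{collar} with a large $k$.

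In the coordinates $z=e^{-kt}$ and $x=kby$, the metric near the attaching sphere is
\begin{equation}\label{model}
\frac{dz^2+|dx|^2}{k^2z^2}+\frac{b^2}{z^2}\,g_{S^{j-1}} .
\end{equation}
Here $|x|\leq kb$, and $Z$ is given by $z\geq1$. We use the same formula to extend the metric to $0<z\leq1$. It is a warped product over the upper half space of curvature $-k^2$. By \eqref{warped}, the only possible eigenvalues of $\Rm$ are $-k^2$ and $z^2/b^2-k^2$. So $\Rm\leq1$ for $z\leq1$.

\emph{The base of the handle.} Fix a smooth non-decreasing function $\chi:[0,\infty)\to[0,1]$ with $\chi(s)=s$ for $s\leq1/2$ and $\chi(s)=1$ for $s\geq2$. Fix $R$ so large that
\[
Q(x)=|x|^2+\chi(|x|^2/R^2)
\]
has positive definite Hessian. These choices do not depend on $k$, and we assume $k\geq2R$. Define
\[
\Omega=\{z>0:\ z^2\geq\chi(|x|^2/R^2)\}=\{z>0:\ z^2+|x|^2\geq Q(x)\}.
\]
This set contains $\{z\geq1\}$, and coincides with it where $|x|\geq\sqrt2R$. Where $z^2<1/2$, it coincides with the cone $\{|x|\leq Rz\}$.

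We claim that $\partial\Omega$ is strictly convex. Take a point $(x_0,z_0)$ of the boundary, and let $L$ be the affine function tangent to $Q$ at $x_0$. Then $\Omega$ lies in $\{z^2+|x|^2\geq L(x)\}$. In the upper half space, this set is bounded by a hemisphere centered on $\{z=0\}$, which is totally geodesic and passes through $(x_0,z_0)$. As $Q-L$ has a non-degenerate minimum at $x_0$, the principal curvatures of $\partial\Omega$ along the half space are positive. The principal curvature along $S^{j-1}$ is $\nu(\log(b/z))$. It is positive too, because $\Omega$ lies above a graph and so $dz(\nu)<0$.

\emph{The rest of the handle.} Take Fermi coordinates around the axis $\{x=0\}$:
\[
e^{-k\tau}=\sqrt{z^2+|x|^2},\qquad \sinh(k\rho)=|x|/z .
\]
We have $1/z=e^{k\tau}\cosh(k\rho)$, so \eqref{model} becomes
\[
g_H+\cosh^2(k\rho)\,\big(d\tau^2+b^2e^{2k\tau}g_{S^{j-1}}\big).
\]
Here $g_H$ is the metric of the $(n-j)$-dimensional hyperbolic space of curvature $-k^2$ (a line if $j=n-1$), and $\rho$ is the distance to its origin. Let $B$ be the ball $\{\sinh(k\rho)\leq R\}$ in that space, and let $\tau_0=(\log2)/k$. For $\tau$ near $\tau_0$, the set $\Omega$ is the tube with cross section $B$.

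Let $D$ be the $j$-dimensional cap of lemma \ref{cap} with parameters $k$ and $2b$. We identify its coordinate $t$ with $\tau-\tau_0$, and set
\[
Z'=Z\cup N\cup(B\times D),\qquad N=\Omega\cap\{z\leq1,\ \tau\leq\tau_0,\ |x|\leq\sqrt2R\}.
\]
On $B\times D$ we use the metric $g_H+\cosh^2(k\rho)g_D$. The metrics match smoothly by lemma \ref{cap}(2).

This is indeed the manifold in the statement. If we used $\min\{s,1\}$ instead of $\chi(s)$, the added part would be a product of $B$ and a $j$-dimensional disc, attached along $S^{j-1}\times\{|y|\leq R/(kb)\}$ by the given map. The function $\chi$ rounds the corner.

By \eqref{warped}, the eigenvalues of $\Rm$ on $B\times D$ are $-k^2$ and those of
\[
\frac{\Rm_D-k^2\sinh^2(k\rho)}{\cosh^2(k\rho)} ,
\]
so $\Rm\leq1$. The principal curvatures of $\partial B\times D$ are $k\coth(k\rho)$ and $k\tanh(k\rho)$. Hence all of $\partial Z'$ is strictly convex.

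\emph{The inradius.} On $N$ we have $z\geq1/(2\sqrt{1+R^2})$. Starting at a point of $N$ and increasing $|x|$, with the other coordinates fixed, we reach $\partial Z'$ after a length at most $C_1/k$, where $C_1$ depends only on $R$. The radius of $B$ satisfies a bound of the same form. Every point of $\partial Z$ lies in $\partial Z'$ or in $N$. So $\inrad Z'\leq\inrad Z+\alpha$ if $k$ is large enough.

\emph{Closed geodesics.} Let $\gamma$ be a non-constant closed geodesic in $Z'$. There are three cases:
\begin{itemize}
\item $\gamma$ is contained in $B\times\operatorname{int}D$. Its projection to $D$ is not a point, because $B$ has no closed geodesics. So the projection traces a closed geodesic of $D$.
\item $\gamma$ meets $B\times\operatorname{int}D$, but is not contained in it. A maximal arc of $\gamma$ in that set projects to a non-constant geodesic of $D$ with both ends on $\partial D$.
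\item $\gamma$ is contained in $Z\cup N$. For the metric \eqref{model}, the levels of $t=-(\log z)/k$ have shape operator $kI$. By lemma \ref{no maximum}, $\gamma$ does not meet $\{z<1\}$, so it is contained in $Z$.
\end{itemize}
The projection to $D$ does not increase lengths. So $\gamma$ has length at least $2\pi-4\delta$, by lemma \ref{cap}(4) in the first two cases, and because $Z$ is admissible in the third.
\end{proof}

\section{Proof of the main theorems}

\subsection{Proof of theorem \ref{thin}}

A Euclidean ball of radius $\delta/2$ is admissible. We obtain $W$ from it by attaching $m$ handles, with indices between $1$ and $n-1$. Apply proposition \ref{handle} to each of them in turn, with $\alpha=\delta/(2m+2)$. We find that
\begin{equation}\label{thin admissible}
W\text{ has an admissible metric with }\inrad W\leq\delta .
\end{equation}
Now multiply all lengths by $\pi/(\pi-2\delta)>1$. We keep $\Rm\leq1$ and the convexity of the boundary, and we get $\ell(W)\geq2\pi$. The inradius is at most $\varepsilon$ if $\delta$ is small. \qed

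\subsection{Proof of theorem \ref{main}}

Remove an open coordinate ball from $M$. We obtain a compact connected manifold $W$ and a diffeomorphism $\varphi:\partial W\to S^{n-1}$ such that $M=W\cup_\varphi D^n$. Give $W$ a metric as in \eqref{thin admissible}, and let $P\subset\partial W$ be the open set of lemma \ref{collar}.

A M\"obius transformation of $S^{n-1}$ extends to a diffeomorphism of the closed disc, so we can compose $\varphi$ with one without changing $M$. We choose it so that $\varphi(P)$ contains a fraction at least $1-\delta$ of the volume of $S^{n-1}$.

Apply lemma \ref{collar} with $h=\varphi^*g_{S^{n-1}}$ and a large $k$. Then glue along $\varphi$ the $n$-dimensional cap $D$ of lemma \ref{cap}, with the same $k$ and $b$. The result is a smooth metric on $M$ with $\Rm\leq1$.

A closed geodesic of $M$ is contained in $W$, or is contained in $D$, or has a non-constant arc in $D$ with both ends on $\partial D$. In all three cases it has length at least $2\pi-4\delta$.

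Let $p$ be the center of $D$, and let $a\leq\pi+\delta$ be the length of the radii. Every point of $W$ is within $\delta$ of $\partial D$, so
\[
d(p,x)\leq\pi+2\delta\qquad\text{for all }x\in M .
\]

Let $U$ be the union of the open radii of $D$ that end in $P$. Take $x,y\in U$, at radial distances $r$ and $r'$ from $p$. We can join them through $p$, with length $r+r'$. By lemma \ref{collar}(2), we can also join them through $W$, with length at most $(a-r)+3\delta+(a-r')$. Taking the average of the two bounds,
\[
d(x,y)\leq a+\tfrac32\delta\leq\pi+3\delta .
\]

By rotational symmetry, $\vol U\geq(1-\delta)\vol D$. By lemmas \ref{collar}(3) and \ref{cap}(5),
\[
\frac{\vol W}{\vol D}\leq\frac{V}{c_nk^{n-1}} ,
\]
which is less than $\delta$ for large $k$. Hence $\vol U\geq(1-2\delta)\vol M$.

Finally, multiply all lengths by $\pi/(\pi-2\delta)$. Now $\Rm\leq1$ and $\ell(M)\geq2\pi$, so $\inj M\geq\pi$ by \eqref{Klingenberg}. Properties (2) and (3) hold if $\delta$ was chosen small enough in terms of $\varepsilon$. \qed

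\subsection{Proof of the corollaries}

Corollary \ref{ratios} follows from theorem \ref{main} and the general inequalities $\inj\leq\rad$ and $\diam\leq2\rad$.

The pointwise bounds in corollary \ref{cut time} follow from $\inj\leq\tc\leq\diam$. For the other bound, take any $T>\pi+\varepsilon$. If $\tc(v)\geq T$, the points $\gamma_v(0)$ and $\gamma_v(T)$ are at distance $T$, so one of them lies outside $U$. The geodesic flow preserves $\mu$, so each of these two events has probability at most $\varepsilon$. Thus $\mu\{\tc\geq T\}\leq2\varepsilon$, and we let $T$ decrease to $\pi+\varepsilon$. It follows that
\[
\int_{SM}|\tc-\pi|^q\,d\mu\leq\varepsilon^q+2\varepsilon(\pi+2\varepsilon)^q ,
\]
which tends to $0$ with $\varepsilon$. \qed

\section{Further questions}

Our construction loses a factor $2$ in the diameter because, for two points on different handles of $W$, the only path that we control goes through $p$.

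\begin{question}
Is $1/2$ the best constant in corollary \ref{ratios} that is valid for all closed manifolds?
\end{question}

Our metrics also have very large volume, and very negative curvature on $W$.

\begin{question}
Suppose a closed manifold has a sequence of metrics with $\inj\geq\pi$, $\rad\to\pi$ and bounded volume. Must it have the cohomology ring of a compact rank one symmetric space?
\end{question}

\end{document}
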